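\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\bn}{\mathbf n}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bF}{\mathbf F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\rank}{\operatorname{rank}}
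\newcommand{\Nm}{\operatorname{Nm}}

\title{\bfseries Dynamical Chowla conjecture for polynomials\\ of small Birch rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Wang and Yang recently proved the dynamical Chowla conjecture for integer polynomials of degree $d$ whose leading form has Birch rank greater than $(d-1)2^{d-1}$. We dispense with the hypothesis on the leading form. We prove the conjecture for every polynomial of degree $d$ that cannot be expressed in terms of boundedly many polynomials of degree at most $11d/20$. For $d\le10$, and for all $d$ under the generalized Lindel\"of hypothesis, $11d/20$ can be replaced by $d/2$, which is best possible for even $d$. In particular, the conjecture holds for every cubic polynomial that depends on sufficiently many variables. In degree two we prove it for every polynomial that depends on at least two variables, such as $n_1^2+n_2^2+1$.
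\end{abstract}

\section{Introduction}

For a nonzero integer $n$, let $\Omega(n)$ count the prime factors of $|n|$ with multiplicity. Set $\Omega(0)=0$ and $\lambda(n)=(-1)^{\Omega(n)}$. A conjecture of Chowla \cite{Chowla}, extended to several variables, predicts that $\lambda$ has mean zero on the values of any integer polynomial that is not a constant multiple of a square. It is open even for $n^2+1$.

Let $(X,\nu,T)$ be a uniquely ergodic topological dynamical system. Bergelson and Richter \cite{BR} strengthened the prime number theorem by showing that $T^{\Omega(n)}x$ is equidistributed with respect to $\nu$ for every $x\in X$. Write $[N]=\{1,\dots,N\}$. We say that $P\in\Z[X_1,\dots,X_k]$ has the \emph{dynamical Chowla property} if, for every uniquely ergodic system and every $f\in C(X)$,
\begin{equation}\label{eq:main}
 \lim_{N\to\infty}\frac1{N^k}\sum_{\bn\in[N]^k}f\bigl(T^{\Omega(P(\bn))}x\bigr)=\int_Xf\dd\nu
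 \qquad\text{uniformly in }x\in X.
\end{equation}
The rotation on two points gives Chowla's statement. Wang and Yi \cite[Conjecture 11.1]{WYi} conjectured that this limit holds at every $x$, for all primitive $P$ whose absolute values are not perfect powers. It was proved for $n_1^2+n_2^2$ by Donoso, Le, Moreira and Sun \cite{DLMS}. Qi and Zheng \cite{QZ} treated definite binary quadratic forms and irreducible binary cubic forms.

The \emph{Birch rank} of $r$ forms of the same degree is the codimension in $\C^k$ of the set on which their Jacobian matrix has rank less than $r$. Let $\B(P)$ be the Birch rank of the leading form of $P$. Destagnol and Sofos \cite{DS} proved Chowla's conjecture for nonsingular forms of degree $d$ in more than $(d-1)2^d$ variables. The closest work to ours is that of Wang and Yang \cite[Theorem 1.1]{WY}. They established the limit in \eqref{eq:main}, at every $x$, when
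\begin{equation}\label{eq:WY}
 \B(P)>(d-1)2^{d-1}.
\end{equation}
They note that refinements of Birch's theorem \cite{Birch}, such as \cite{DW}, lower the right side. Such refinements still require a leading form of large rank. In this article we treat polynomials whose Birch rank may be as small as $1$.

\subsection{Main results for polynomials of arbitrary degree}

For real $s\ge1$, let $\rank_s(P)$ be the least $m$ such that $P\in\Q[Q_1,\dots,Q_m]$ for some rational polynomials $Q_i$ of degree at most $s$. This is a version of the degree rank of Green and Tao \cite{GT}. Thus $\rank_1(P)$ is the number of variables on which $P$ really depends. If $s<d=\deg P$, then
\[
 \B(P)\le d\cdot\rank_s(P),
\]
since the leading form of $P$ is singular wherever all nonconstant homogeneous parts of the $Q_i$ vanish. Qualitatively, \eqref{eq:WY} says that $P$ cannot be built from few polynomials of degree $d-1$. Our first theorem replaces $d-1$ by about $d/2$.

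The generalized Lindel\"of hypothesis (GLH) is the bound $L(\frac12+it,\chi)\ll_\varepsilon(q(1+|t|))^\varepsilon$ for all Dirichlet characters $\chi$ modulo $q$. It follows from the generalized Riemann hypothesis.

\begin{theorem}\label{thm:half}
For every $d\ge2$ there is a constant $K_d$, independent of $k$, such that every $P\in\Z[X_1,\dots,X_k]$ of degree $d$ with
\[
 \rank_{11d/20}(P)>K_d
\]
has the dynamical Chowla property. Under GLH it suffices that $\rank_{d/2}(P)>K_d$.
\end{theorem}

For small $d$ the numbers $11d/20$ and $d/2$ have the same integer part. This gives an unconditional result at $d/2$.

\begin{corollary}\label{cor:small}
Let $2\le d\le10$ or $d\in\{12,14,16,18\}$. Every integer polynomial $P$ of degree $d$ with $\rank_{d/2}(P)>K_d$ has the dynamical Chowla property. In particular, this is true of every cubic polynomial, reducible or not, that is not a polynomial in $K_3$ linear forms.
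\end{corollary}

For even $d$ the threshold $d/2$ cannot be lowered, because squares do not have the dynamical Chowla property.

\begin{proposition}\label{prop:sharp}
Let $d\ge4$ be even and $1\le s<d/2$. There are squares $P=G^2$ of degree $d$ with $\rank_s(P)$ arbitrarily large.
\end{proposition}

The same threshold occurs in Karam's work \cite{Karam} on the ranges of polynomials over prime fields.

We deduce Theorem~\ref{thm:half} from an explicit result. Put
\[
 \rho(R,D)=\Bigl(R+\tfrac12DR(R-1)\Bigr)(D-1)2^{D-1}.
\]
Let $\bF=(F_1,\dots,F_R)$ be a system of nonconstant integer polynomials of maximal degree $D\ge2$. We call $\bF$ \emph{regular} if its leading forms of degree $1$ are linearly independent and, for each degree $j\ge2$ that occurs, its leading forms of degree $j$ have Birch rank greater than $\rho(R,D)$.

\begin{theorem}\label{thm:relative}
Let $\bF$ be regular. Let $P=GF_1+G'$ be an integer polynomial of degree $d$, where $G,G'\in\Q[F_2,\dots,F_R]$, $G\ne0$ and $\deg(GF_1)\le d$. If $\deg F_1>11d/20$, then $P$ has the dynamical Chowla property. Under GLH it suffices that $\deg F_1>d/2$.
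\end{theorem}

The case $R=1$ is the theorem of Wang and Yang, with exactly the bound \eqref{eq:WY}. The case $R=2$ covers, for example, $X_0^2F+g(X_0)$, where $F$ is a nonsingular cubic form in at least $41$ further variables and $\deg g\le5$. This polynomial has Birch rank $1$.

These results have two limitations. First, our constant $K_d$ is very large, and for $d\ge3$ we do not lower the bound \eqref{eq:WY} for a general leading form. Second, we do not reach $d/2$ unconditionally for all $d$. To do so one must handle $X_0^d+F$ with $\deg F=\lfloor d/2\rfloor+1$. The values of this polynomial up to $Y$ lie in a sparse family of intervals of length $Y^{1/2+O(1/d)}$. Cancellation of the M\"obius function in all intervals of length $Y^{\theta+\varepsilon}$ was shown for $\theta=11/20$ in \cite{MT} and for $\theta=19/35$ in \cite{MPPTW}. We need such estimates for progressions to large moduli as well, and obtain them with $\theta=11/20$.

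\subsection{Quadratic polynomials}

In degree two we obtain the optimal constant $K_2=1$.

\begin{theorem}\label{thm:quadratic}
Every quadratic polynomial in $\Z[X_1,\dots,X_k]$ that is not a polynomial in a single linear form has the dynamical Chowla property.
\end{theorem}

In particular, for $d=2$ the condition $\B(P)\ge3$ in \eqref{eq:WY} can be weakened to $\B(P)\ge2$. Only the one-variable problem remains in this degree. Wang and Yang treated three squares plus one, and we can remove one square.

\begin{corollary}
For all integers $a\ne0$ and $h$, the polynomials $n_1^2+an_2^2+h$ and $n_1n_2+h$ have the dynamical Chowla property. In particular,
\[
 \lim_{N\to\infty}\frac1{N^2}\sum_{n_1,n_2\le N}\lambda(n_1^2+n_2^2+1)=0.
\]
\end{corollary}

The corresponding sums of multiplicative functions are of Titchmarsh type. Closely related sums were evaluated by Drappeau and Topacogullari \cite{DT} and by Fouvry and Tenenbaum \cite{FT}.

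\subsection{Main ideas in the proofs}

We show that the distribution of $\Omega(P(\bn))$ is almost invariant under the shift by $1$. As in \cite{BR}, we do so by comparing prime divisors with divisors that are products of two primes. In Section~\ref{sec:bilinear} we weight these two kinds of divisors so that their Dirichlet polynomials agree up to a very small error. The problem then becomes one about bilinear sums with no main term.

In Section~\ref{sec:short} we estimate these sums on short arithmetic progressions. We follow the strategy of Matom\"aki and Ter\"av\"ainen \cite{MT}, using a mean value theorem of Choi and Kumchev \cite{CK}.

In Section~\ref{sec:half} we use Schmidt's regularization \cite{Schmidt} to express $P$ in terms of a regular system. A member of degree greater than $d/2$ can only occur linearly. The second moment argument of \cite{WY}, applied to the whole system, shows that this member can be shifted while the others stay fixed. Hence the distribution of $P(\bn)$ is close to a mixture of short progressions.

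For quadratics of rank two there is no such linear variable. In Section~\ref{sec:quadratic} we use Hecke characters and a dispersion estimate of Fouvry and Radziwi\l\l\ \cite{FR} instead.

\section{Bilinear sums}\label{sec:bilinear}

We write $e(u)=\exp(2\pi iu)$. The vector $\bn$ is uniformly distributed on $[N]^k$, and $\E$ and $\PP$ denote expectation and probability. For $c:\Z\to[-1,1]$, put
\[
 \Delta_c(n)=c(\Omega(n)+1)-c(\Omega(n)),\qquad \alpha_c(m)=c(\Omega(m)+2).
\]
\emph{All estimates below are uniform in $c$.} Multiplying $n\neq0$ by a given nonzero integer amounts to translating $c$.

\begin{lemma}\label{lem:shift}
If $\E\,\Delta_c(P(\bn))=o(1)$ as $N\to\infty$, then $P$ has the dynamical Chowla property.
\end{lemma}
\begin{proof}
This is standard; compare \cite[Lemma A.2]{WY}. Let $f$ be real with $|f|\le1$, and put $f_J=J^{-1}\sum_{0\le i<J}f\circ T^i$. Taking $c(j)=f(T^{i+j}x)$ for $j\ge0$ shows that, for fixed $J$, replacing $f$ by $f_J$ changes the average in \eqref{eq:main} by $o(1)$, uniformly in $x$. By unique ergodicity, $f_J\to\int f\dd\nu$ uniformly as $J\to\infty$.
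\end{proof}

Let $Y$ be a large parameter, and let $A$ denote an arbitrarily large fixed constant. Put
\[
 L=\log Y,\qquad \mathcal L=\tfrac1{20}\log L,\qquad Z_0=\exp(L^{3/4}),\qquad Z_1=\exp(2L^{4/5}).
\]
Let $\varrho(u)=1/(\mathcal Lu)$ on $[L^{3/4},L^{4/5}]$ and $\varrho(u)=0$ elsewhere, so that $\int\varrho=1$. Put $\varrho_2(u)=\int\varrho(v)\varrho(u-v)\dd v$. Fix an integer $M\ge1$. For primes $p\equiv1\pmod M$, define
\[
 \gamma(p)=\varphi(M)\varrho(\log p)\log p,\qquad
 \beta_1(p)=\varphi(M)\varrho_2(\log p)\log p,
\]
and let $\gamma$ and $\beta_1$ vanish at all other integers. With $*$ denoting Dirichlet convolution, put
\[
 \beta_2=\gamma*\gamma,\qquad \beta=\beta_1-\beta_2.
\]
Since $u\varrho_2(u)=2\int v\varrho(v)\varrho(u-v)\dd v\le2/\mathcal L$, we have $\gamma,\beta_1\ll1/\mathcal L$. Thus $|\beta|\le1$ for large $Y$. Moreover, $\beta$ is supported on integers $b\le Z_1$ with $b\equiv1\pmod M$ that have one or two prime factors, each at least $Z_0$.

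\begin{definition}
A positive integer $q\le Y$ is \emph{good} if no Dirichlet $L$-function modulo $q$ has a zero in the region $\Re s\ge1-L^{-7/10}$, $|\Im s|\le2Y$.
\end{definition}

Divisors of good integers are good.

\begin{lemma}\label{lem:good}
For large $Y$, every $q\le L^A$ is good. Moreover, there is a set $\mathcal E$ of at most $\exp(O(L^{3/10}))$ integers such that every $q\le Y$ that is not good has a divisor in $\mathcal E$. All members of $\mathcal E$ exceed $L$, and all but at most one exceed $\exp(L^{3/5})$.
\end{lemma}
\begin{proof}
Let $\mathcal E$ consist of the conductors $r\le Y$ of the primitive characters whose $L$-function vanishes in the region. The number of zeros with $\Re s\ge\sigma$ and $|\Im s|\le U$, over all primitive characters of conductor at most $Q$, is $\ll(Q^2U)^{3(1-\sigma)}(\log QU)^{O(1)}$; see \cite[Chapter 12]{Mont}. This bounds $|\mathcal E|$.

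The Vinogradov--Korobov zero-free region has width $\gg(\log r+L^{2/3}(\log L)^{1/3})^{-1}$ for $|\Im s|\le2Y$, apart from exceptional real zeros. So a member $r\le\exp(L^{3/5})$ of $\mathcal E$ arises from an exceptional zero. By the Landau--Page theorem there is at most one such $r$. By Siegel's theorem it exceeds $L^A$.
\end{proof}

\begin{lemma}\label{lem:beta}
Let $qM$ be good, let $\chi$ be a character modulo $q$, and let $|t|\le Y$. Then for all $y\ge1$,
\[
 \sum_{b\le y}\beta(b)\chi(b)b^{-it}\ll_AyL^{-A}.
\]
\end{lemma}
\begin{proof}
Detect the condition $p\equiv1\pmod M$ by characters, apply Perron's formula, and move the contour to $\Re s=1-\frac12L^{-7/10}$. On this line the logarithmic derivatives are $O(L^2)$. For $Z_0\le y\le Z_1$ we obtain
\[
 \varphi(M)\sum_{\substack{p\le y\\p\equiv1\ (M)}}\chi(p)p^{-it}\log p
 =\delta\frac{y^{1-it}}{1-it}+O\bigl(y\exp(-\tfrac13L^{1/20})\bigr),
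\]
where $\delta\in\{0,1\}$ depends only on $\chi$ and $M$.

Consider the measure on $\R$ with mass $\gamma(p)\chi(p)p^{-1-it}$ at each point $\log p$. By partial summation, its distribution function is uniformly within $O(L^{-A})$ of that of $\delta\varrho(u)e^{-itu}\dd u$. The same holds with $\beta_1$ and $\varrho_2$ in place of $\gamma$ and $\varrho$. In particular,
\begin{equation}\label{eq:mass}
 \sum_p\frac{\gamma(p)}p=1+o(1),\qquad\sum_p\frac{\beta_1(p)}p=1+o(1).
\end{equation}
All these measures therefore have bounded total variation, so the approximation is preserved under convolution. Since $\delta^2=\delta$, we get for both $j=1$ and $j=2$
\[
 \sum_{b\le y}\beta_j(b)\chi(b)b^{-1-it}=\delta\int_0^{\log y}\varrho_2(u)e^{-itu}\dd u+O(L^{-A}).
\]
Subtract the two formulas and sum by parts.
\end{proof}

\begin{proposition}\label{prop:TK}
Let $\kappa\in\{1,2\}$ and $1\le q\le Y$, and let $n$ be a random nonzero integer coprime to $q$. Suppose that
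\[
 \PP(l\mid n)=(1+o(1))\kappa^{\Omega(l)}/l
\]
uniformly for all $l$ coprime to $q$ that are products of one or two distinct primes $p\equiv1\pmod M$ in $[Z_0,Z_1]$. Then
\[
 \E\,\Bigl|\Delta_c(n)-\sum_{bm=|n|}\kappa^{-\Omega(b)}\beta(b)\alpha_c(m)\Bigr|=o(1).
\]
\end{proposition}
\begin{proof}
Put $V_0=\kappa^{-1}\sum_{p\mid n}\gamma(p)$, and $V_j=\kappa^{-j}\sum_{b\mid n}\beta_j(b)$ for $j=1,2$. The inner sum in the statement equals
\[
 c(\Omega(n)+1)V_1-c(\Omega(n))V_2.
\]
The primes dividing $q$ contribute $O(L/Z_0)$ to \eqref{eq:mass}. Hence $V_0$ and $V_1$ have mean $1+o(1)$ and second moment $1+o(1)+O(1/\mathcal L)$. It follows that $\E|V_1-1|$ and $\E|V_0^2-1|$ tend to zero. Finally, $0\le V_0^2-V_2\le\sum_{p\mid n}\gamma(p)^2$, and the right side has mean $O(1/\mathcal L)$.
\end{proof}

For $\kappa=1$ the inner sum is $(\alpha_c*\beta)(|n|)$. In our applications the value $n=0$ has probability at most a fixed negative power of $Y$, and we discard it without comment.

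\section{Short arithmetic progressions}\label{sec:short}

In this section and the next, put $\theta=11/20$, or $\theta=1/2$ if GLH is assumed. We take $M=1$.

\begin{proposition}\label{prop:short}
Fix $\varepsilon>0$. Let $a,q,H$ be integers such that $|q|$ is good, $H\ge Y^{\theta+\varepsilon}$ and $|a|+|q|H\le Y$. Then, uniformly as $Y\to\infty$,
\[
 \sum_{t=1}^H\Delta_c(a+qt)=o(H).
\]
\end{proposition}

Put $\eta=\min\{\varepsilon/4,1/30\}$ and $w=Y^\eta$. A \emph{basic sequence of length $S$} is a convolution $a_1*\dots*a_J$, with $J=O_\eta(1)$, satisfying the following conditions. Each $a_i$ is bounded by $1$ and supported on $(N_i,2N_i]$, where $N_i\ge\frac12$ and $\prod_iN_i=S$. Whenever $N_i>w^2$, the sequence $a_i$ equals $1$ on this interval.

\begin{lemma}\label{lem:decomp}
There is a sequence $\alpha\ll L$ on $[1,Y]$ with the following properties. It agrees with $\alpha_c$ except at multiples of $p^2$ for primes $p>w$. On $[1,Y]$ it is an integral of basic sequences against a complex measure of total variation $L^{O_\eta(1)}$.
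\end{lemma}
\begin{proof}
We use an identity of Linnik's type, as in \cite{DT}. Let $\zeta_w(s)=\prod_{p>w}(1-p^{-s})^{-1}$. For $|z|=1$, define $g_z$ by
\[
 \sum_mg_z(m)m^{-s}=\zeta_w(s)^z\prod_{p\le w}(1-zp^{-s})^{-1}.
\]
Then $|g_z|\le1$, and $g_z(m)=z^{\Omega(m)}$ unless $p^2\mid m$ for some $p>w$. Since $\Omega(m)\le2L$ for $m\le Y$, we may take
\[
 \alpha(m)=\int_0^1g_{e(u)}(m)\sum_{0\le j\le2L}c(j+2)e(-ju)\dd u.
\]
In the expansion $\zeta_w^z=\sum_j\binom zj(\zeta_w-1)^j$, the terms with $j>1/\eta$ do not affect the coefficients up to $Y$. Let $\mathbf 1_w$ be the indicator of the integers with no prime factor above $w$. On $[1,Y]$, the function $g_z$ is then a bounded linear combination of
\[
 1^{*j}*(\mu\mathbf 1_w)^{*j}*(z^\Omega\mathbf 1_w),\qquad0\le j\le1/\eta.
\]

Let $g$ be $z^\Omega\mathbf 1_w$ or $\mu\mathbf 1_w$, and let $m\le Y$ satisfy $\mathbf 1_w(m)=1$. List the prime factors of $m$ in increasing order. Cut the list into blocks, closing each block as soon as its product exceeds $w$. This gives a unique factorization $m=m_1\cdots m_r$ with $r\le1+1/\eta$ such that
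\[
 m_i/P^+(m_i)\le w<m_i,\quad P^+(m_i)\le P^-(m_{i+1})\quad(i<r),\qquad m_r\le w.
\]
Here $P^+$ and $P^-$ are the largest and smallest prime factors, with $P^-(1)=\lfloor w\rfloor+1$. We have $g(m)=\prod_ig(m_i)$, provided that for $g=\mu\mathbf 1_w$ we retain only the factorizations with $P^+(m_i)<P^-(m_{i+1})$.

For integers $v,v'\in[1,w+1]$ we have $\mathbf 1_{v\le v'}=\int_0^1e((v-v')u)\sum_{0\le l\le w}e(lu)\dd u$, and the kernel has $L^1$ norm $O(L)$. This separates the variables $m_i$. Thus $g$ is an integral, of total variation $L^{O_\eta(1)}$, of convolutions of $O_\eta(1)$ sequences that are bounded by $1$ and supported on $[1,w^2]$. A dyadic decomposition completes the proof.
\end{proof}

\begin{lemma}\label{lem:mean}
Let $a(m)$ be a basic sequence of length $S$, where $Y^{1/3}\le S\ll Y$. Put $\D(t,\chi)=\sum_ma(m)\chi(m)m^{-it}$. If $U\ge2$ and $qU\le S^{1-\theta}Y^{-\varepsilon/2}$, then
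\[
 \sum_{\chi\bmod q}\int_{-U}^U|\D(t,\chi)|\dd t\ll SL^{O_\eta(1)}.
\]
\end{lemma}
\begin{proof}
\emph{The case $\theta=11/20$.} We use \cite[Theorem 2.1]{CK}. It bounds the left side by $(S+qUS^{11/20})L^{O(1)}$ when $\D$ is a product of three Dirichlet polynomials of the following kind. The first two have divisor-bounded coefficients and length $\ll S^{11/20}$. The third either has all coefficients equal to $1$, or has coefficients bounded by $1$ and length $\ll S^{8/35}$.

Let $j$ be the least index with $N_1\cdots N_j>S^{11/20}$. Take the product of the factors with $i<j$, the product of those with $i>j$, and the $j$th factor. Since $w^2\le S^{8/35}$, the theorem applies after the first two are split into $O(1)$ dyadic ranges.

\emph{The case $\theta=1/2$.} Call the $i$th factor long if $N_i>w^2$, and short otherwise. Let $S_1$ and $S_2$ be the products of the $N_i$ over the short and the long factors, respectively. Recall that a Dirichlet polynomial of length $S'\ll Y$ with divisor-bounded coefficients has mean square $\ll(qU+S')S'L^{O(1)}$, summed over $\chi$ and integrated over $|t|\le U$; see \cite[Chapter 6]{Mont}.

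If $S_1\ge S^{1/2}$, some product of short factors has length in $[S^{1/2}w^{-2},S^{1/2}]$. This product and its cofactor both have length at least $qU$, so Cauchy--Schwarz gives the claim.

Suppose that $S_1<S^{1/2}$. By GLH and Perron's formula, each long factor is $\ll N_i^{1/2}Y^{o(1)}+\delta_\chi N_i/(1+|t|)$, where $\delta_\chi$ indicates the principal character. The product of the long factors is therefore
\[
 \ll S_2^{1/2}Y^{o(1)}+\delta_\chi S_2/(1+|t|).
\]
The second term contributes $O(SL)$. By Cauchy--Schwarz, the first contributes
\[
 \ll Y^{o(1)}\bigl(S_2\cdot qU\cdot(qU+S_1)S_1\bigr)^{1/2}\ll SY^{-\varepsilon/4+o(1)}.\qedhere
\]
\end{proof}

We need the following form of Perron's formula. Let $g$ be divisor-bounded and supported on integers $n\asymp y\ll Y$ in one residue class modulo $q$. For $y_1,y_2\asymp y$,
\begin{equation}\label{eq:Perron}
 \sum_{y_1<n\le y_2}g(n)=\frac1{2\pi}\int_{y_1}^{y_2}\int_{-U}^U\sum_ng(n)\Bigl(\frac un\Bigr)^{it}\dd t\,\frac{\mathrm du}u
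 +O\Bigl(Y^{o(1)}\Bigl(1+\frac y{qU}\Bigr)\Bigr).
\end{equation}
Indeed, the error arising from each $n$ is $\ll|g(n)|\sum_{j=1}^2\min\{1,y/(U|n-y_j|)\}$.

\begin{proof}[Proof of Proposition~\ref{prop:short}]
After dividing by $\pm\gcd(a,q)$, we may assume that $q>0$ and $(a,q)=1$. For $(l,q)=1$, the proportion of terms divisible by $l$ is $1/l+O(1/H)$. So Proposition~\ref{prop:TK} allows us to replace $\Delta_c(n)$ by $(\alpha_c*\beta)(|n|)$.

Let $\alpha$ be as in Lemma~\ref{lem:decomp}. Both $\alpha_c*\beta$ and $\alpha*\beta$ are $O(L^3)$. Only $O(H/w+Y^{1/2})$ terms are divisible by $p^2$ for some $p>w$, so we may replace $\alpha_c$ by $\alpha$. We may also discard the terms with $|n|\le qHY^{-\varepsilon/4}$. The remaining values of $|n|$ form $O(L)$ sets of the shape
\[
 \{y_1<n\le y_2:\ n\equiv a'\ (\mathrm{mod}\ q)\},\qquad a'=\pm a,
\]
where $qHY^{-\varepsilon/4}\le y_1\le y_2\le Y$ and $y_2-y_1\le\min\{y_1,qH\}$.

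Let $\beta_B$ be the restriction of $\beta$ to $(B,2B]$. By Lemma~\ref{lem:decomp}, it suffices to bound the sum of $\alpha'*\beta_B$ over such a set by $O(HL^{-A})$, where $\alpha'$ is a basic sequence of length $S$ and $SB\asymp y_1$. Since $B\le Z_1$, we have $S=y_1Y^{-o(1)}\ge Y^{1/3}$. Take $U=2Y^{\varepsilon/4}y_1/(qH)\ge2$. Then
\[
 qU\le2y_1^{1-\theta}Y^{-3\varepsilon/4}\le S^{1-\theta}Y^{-\varepsilon/2}.
\]
Apply \eqref{eq:Perron} and detect the residue class by characters. By Lemmas~\ref{lem:beta} and~\ref{lem:mean}, the sum is
\[
 \ll\frac{qH}{\varphi(q)y_1}\cdot BL^{-A}\cdot SL^{O_\eta(1)}+HY^{-\varepsilon/4+o(1)}\ll HL^{O_\eta(1)-A}.
\]
Since $A$ is arbitrary, the proposition follows.
\end{proof}

\section{Proofs of Theorems~\ref{thm:half} and~\ref{thm:relative}}\label{sec:half}

\begin{lemma}\label{lem:invariance}
Let $\bF$ be regular, let $d_i=\deg F_i$, and put $p_N(\mathbf y)=\PP(\bF(\bn)=\mathbf y)$. For every $\delta>0$ there is an integer $W_0\ge1$ such that, for each fixed multiple $W$ of $W_0$ and all large $N$,
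\[
 \sum_{\mathbf y\in\Z^R}|p_N(\mathbf y+Wt\mathbf e_1)-p_N(\mathbf y)|\le\delta
 \qquad\bigl(t\in\Z,\ |t|\le N^{d_1}/\log N\bigr).
\]
\end{lemma}
\begin{proof}
We apply \cite[Theorem 1.2]{BHB}, in the version for inhomogeneous polynomials described after that theorem, to the system $\bF(\bu)-\bF(\bv)$ in $2k$ variables. Let $r_j$ be the number of its members of degree $j$. Let $\B_j$ be the Birch rank of their leading forms, with $\B_j=2k$ if $j=1$ or $r_j=0$. Put $s_j=\sum_{i\ge j}(i-1)2^{i-1}r_i/\B_i$. The theorem gives the Hardy--Littlewood asymptotic formula, with absolutely convergent singular series and integral, provided that
\begin{equation}\label{eq:BHB}
 \Bigl(\sum_{i\le j}ir_i\Bigr)\Bigl(\frac{2^{j-1}}{\B_j}+s_{j+1}\Bigr)+s_{j+1}+\sum_{i>j}s_ir_i<1
\end{equation}
for $j=0$ and for every degree $j$ that occurs.

The Jacobian of the doubled system is rank deficient only if both of its halves are. Hence $\B_j>2\rho(R,D)$ for all $j$. Put $R'=\sum_{i\le j}r_i$ and $R''=R-R'$. The left side of \eqref{eq:BHB} is less than
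\[
 \frac{(D-1)2^{D-1}}{2\rho(R,D)}\bigl(2R'+DR'R''+R''+R''^2\bigr)
 =\frac{2R+DR'R''+R''(R''-1)}{2R+DR(R-1)}\le1.
\]

Put $E=d_1+\dots+d_R$ and $S_N(\boldsymbol\vartheta)=\E\,e(\boldsymbol\vartheta\cdot\bF(\bn))$. The asymptotic formula states that
\[
 \int_{[0,1]^R}|S_N|^2=(\mathfrak S\mathfrak J+o(1))N^{-E},\qquad
 \mathfrak S=\sum_{\mathbf a\in(\Q/\Z)^R}|C(\mathbf a)|^2,\qquad
 \mathfrak J=\int_{\R^R}|V(\mathbf z)|^2\dd\mathbf z.
\]
Here $C(\mathbf a)$ is the mean of the periodic function $e(\mathbf a\cdot\bF)$ on $\Z^k$, and $V(\mathbf z)=\int_{[0,1]^k}e(\mathbf z\cdot\bF^*)$, where $\bF^*$ is the system of leading forms.

For a fixed integer $Q$, define the major arcs by $\vartheta_i=a_i+z_iN^{-d_i}$, where $\mathbf a$ has order at most $Q$ and $|z_i|\le Q$. Riemann sums over residue classes give $S_N=C(\mathbf a)V(\mathbf z)+o(1)$ uniformly on these arcs. Their contribution is therefore given by the corresponding truncations of $\mathfrak S$ and $\mathfrak J$. Given $\delta'>0$, we can thus choose $Q$ so that the complement of the major arcs contributes at most $\delta'N^{-E}$ for large $N$.

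Take $W_0=Q!$. On the major arcs, $|e(Wt\vartheta_1)-1|\ll_{Q,W}1/\log N$. By Parseval's identity,
\[
 \sum_{\mathbf y}|p_N(\mathbf y+Wt\mathbf e_1)-p_N(\mathbf y)|^2\le(4\delta'+o(1))N^{-E}.
\]
This sum has $O_{\bF}(N^E)$ nonzero terms. Cauchy--Schwarz proves the lemma if $\delta'$ is small enough.
\end{proof}

\begin{lemma}\label{lem:values}
Let $G$ be a nonzero integer polynomial of degree $j<d$, and let $Y\asymp N^d$. Then $|G(\bn)|$ is good with probability $1-o(1)$.
\end{lemma}
\begin{proof}
For $j=0$ this follows from Lemma~\ref{lem:good}. Otherwise choose $\bv\in\Z^k$ at which the leading form of $G$ takes a value $a\ne0$. Then $s\mapsto G(\bn+s\bv)$ has degree $j$ and leading coefficient $a$. Suppose that $r$ divides its values at $j+1$ distinct integers $s_i\in[1,J]$. By Lagrange interpolation, $r$ divides $a\prod_{i<i'}(s_i-s_{i'})$, so $r\le|a|J^{j^2}$.

For large $r$, take $J=\lfloor\min\{N^{1/2},(r/(2|a|))^{1/j^2}\}\rfloor$. Averaging over $s\in[J]$ gives
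\[
 \PP(r\mid G(\bn))\le j/J+O(J/N)\ll r^{-1/j^2}+N^{-1/2}.
\]
By Lemma~\ref{lem:good}, the sum of this bound over $r\in\mathcal E$ is $o(1)$. Finally, $\PP(G(\bn)=0)\ll1/N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:relative}]
Write $P=\Phi(\bF)$, where $\Phi$ is affine in its first variable and the coefficient of that variable represents $G$. Extend $\Delta_c$ by zero to $\Q\setminus\Z$. Given $\delta>0$, choose $W\ge1$ as in Lemma~\ref{lem:invariance} so that $WG$ has integer coefficients. Put $H=\lfloor N^{d_1}/\log N\rfloor$. Applying the lemma to the bounded function $\Delta_c\circ\Phi$, we obtain
\[
 \E\,\Delta_c(P(\bn))=\E\,\frac1H\sum_{t=1}^H\Delta_c\bigl(P(\bn)+tWG(\bn)\bigr)+O(\delta).
\]
Let $Y=CN^d$ with $C$ a large constant. Since $\deg(GF_1)\le d$, we have $|P(\bn)|+|WG(\bn)|H\le Y$. Since $d_1>\theta d$, we have $H\ge Y^{\theta+\varepsilon}$ for some fixed $\varepsilon>0$. By Lemma~\ref{lem:values} and Proposition~\ref{prop:short}, the expectation on the right is $o(1)$. Now let $\delta\to0$ and apply Lemma~\ref{lem:shift}.
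\end{proof}

\begin{lemma}\label{lem:regular}
Any $R_0$ nonconstant rational forms of degree at most $d'\le d$ lie in $\Q[F_1,\dots,F_R]$ for some integer forms $F_i$ of degree at most $d'$, where $R=O_{d,R_0}(1)$. These can be chosen so that the linear ones are independent and those of each degree $j\ge2$ have Birch rank greater than $\rho(R+1,d)$.
\end{lemma}
\begin{proof}
We use a result of Baily and Lampert \cite[\S2.2]{BL}. If $r$ rational forms of degree $j\ge2$ have Birch rank $b$, then some nontrivial rational linear combination of them is a sum of $O_j(r(b+r))$ products of two rational forms of lower degree.

Start from the given forms. If the linear ones are dependent, delete a redundant one. If the rank condition fails in degree $j$, delete a form that occurs in such a linear combination, and adjoin the forms of lower degree. Neither step shrinks the algebra generated by the system.

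Let $r_j$ be the number of forms of degree $j$. Each step decreases $(r_d,\dots,r_1)$ lexicographically, and each such vector has finitely many possible successors. By K\"onig's lemma, the number of steps and the final size of the system are bounded in terms of $d$ and $R_0$. Finally, clear denominators.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:half}]
Apply Lemma~\ref{lem:regular} to the nonconstant homogeneous parts of $P$, and let $K_d$ be the resulting bound for $R$. Since the $F_i$ are homogeneous, $P$ is a linear combination of monomials in the $F_i$ that have degree at most $d$ in $X_1,\dots,X_k$.

Let $I=\{i:\deg F_i>\theta d\}$. As $\theta\ge\frac12$, each of these monomials has at most one factor indexed by $I$. Thus
\[
 P=\sum_{i\in I}G_iF_i+G_0,\qquad G_i,G_0\in\Q[F_j:j\notin I],\qquad\deg(G_iF_i)\le d.
\]
If $G_i=0$ for all $i\in I$, then $\rank_{\theta d}(P)\le K_d$, contrary to the hypothesis. Hence $G_i\ne0$ for some $i\in I$. Theorem~\ref{thm:relative} applies with this $F_i$ in the role of $F_1$.
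\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Let $G=X_1^{d/2}+\dots+X_k^{d/2}$, and suppose that $\rank_s(G^2)\le m$. By Lemma~\ref{lem:regular}, we have $G^2=\Phi(F_1,\dots,F_R)$ with $\deg F_i<d/2$ and $R=O_{d,m}(1)$. If $k$ is large in terms of $d$ and $m$, then $(G,F_1,\dots,F_R)$ is regular. By Lemma~\ref{lem:invariance} with $\delta=1/3$, this system takes three values of the form $\mathbf y$, $\mathbf y+W\mathbf e_1$ and $\mathbf y+2W\mathbf e_1$. Their first coordinates are distinct and have the same square, which is impossible.
\end{proof}

\section{Proof of Theorem~\ref{thm:quadratic}}\label{sec:quadratic}

\begin{lemma}\label{lem:almostall}
Fix an integer $a\ne0$ and put $H=\lfloor Y^{1/4}\rfloor$. Then
\[
 \sum_{|y|\le Y}\Bigl|\sum_{t=1}^H\Delta_c(y+at)\Bigr|=o(YH).
\]
\end{lemma}
\begin{proof}
Take $M=|a|$. Since $\Delta_c$ is even and bounded, it suffices to prove the bound $o(Y'H)$ for $a>0$ and for $y\in(Y',2Y']$ in a fixed class modulo $M$, where $Y/L\le Y'\le Y$. Let $\alpha$ be the restriction of $\alpha_c$ to this class. Recall that $\beta$ is supported on $b\equiv1\pmod M$. So by Proposition~\ref{prop:TK} we may replace the inner sum by $\sum_{y<n\le y+MH}(\alpha*\beta)(n)$.

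Split $\alpha$ and $\beta$ into dyadic pieces of lengths $S$ and $B$, with $SB\asymp Y'$. Apply \eqref{eq:Perron} with $q=1$ and $U=Y^{4/5}\le S$. Each pair of pieces contributes
\[
 \int_y^{y+MH}\Gamma(u)\frac{\mathrm du}u+O(Y^{1/5+o(1)}),
\]
where $\Gamma$ does not depend on $y$. Plancherel's theorem, Lemma~\ref{lem:beta} and the mean value theorem give
\[
 \int_0^\infty|\Gamma(u)|^2\frac{\mathrm du}u\ll(BL^{-A})^2(U+S)S\ll(Y'L^{-A})^2.
\]
By Cauchy--Schwarz, the integrals of $|\Gamma|$ sum over $y$ to $O(HY'L^{-A})$.
\end{proof}

\begin{lemma}\label{lem:level}
Fix $h\ne0$, $M\ge1$ and $a\bmod M$. With $I$ ranging over the subintervals of $[1,Y]$,
\[
 \sum_{\substack{q\le Y^{0.501}\\(q,h)=1}}\max_I\Bigl|\sum_{\substack{n\in I,\ n\equiv a\ (M)\\n\equiv h\ (q)}}(\alpha_c*\beta)(n)\Bigr|\ll_AYL^{-A}.
\]
\end{lemma}
\begin{proof}
We absorb the condition modulo $M$ by restricting $\alpha_c$ to the class $a$. Call this restriction $\alpha$. By Lemmas~\ref{lem:good} and~\ref{lem:beta}, for $(a',q')=1$ and $r\ge1$,
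\begin{equation}\label{eq:SW}
 \sum_{\substack{b\le y,\ (b,r)=1\\b\equiv a'\ (q')}}\beta(b)\ll_A\tau(r)yL^{-A}.
\end{equation}
Indeed, this is trivial for $q'>L^A$, and the condition $(b,r)=1$ removes $O(\tau(r)y/Z_0)$ nonzero terms. Thus $\beta$ satisfies the Siegel--Walfisz condition of \cite{FR}, uniformly in $Y$.

We use \cite[Corollary 1.1(ii)]{FR}. It applies to a divisor-bounded sequence $\alpha$ and a divisor-bounded Siegel--Walfisz sequence $\beta$, both supported on dyadic intervals, when $\beta$ has length between $\exp((\log y)^\varepsilon)$ and $y^{7/90-\varepsilon}$. For $Q\le y^{53/105-\varepsilon}$ and $1\le|h|\le y/12$, it gives
\[
 \sum_{\substack{Q\le q\le2Q\\(q,h)=1}}\Bigl|\sum_{\substack{y<n\le2y\\n\equiv h\ (q)}}(\alpha*\beta)(n)-\frac1{\varphi(q)}\sum_{\substack{y<n\le2y\\(n,q)=1}}(\alpha*\beta)(n)\Bigr|\ll_Ay(\log y)^{-A}.
\]
Fix a large $A'$, and apply this to the dyadic pieces of our sequences, for $YL^{-A'}\le y\le Y$. The subtracted terms are negligible, as we see by summing first over $b$ and using \eqref{eq:SW}.

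It remains to insert the maximum. Since $\alpha*\beta\ll L^2$, moving the endpoints of $I$ to multiples of $YL^{-A'}$ costs $O(YL^{3-A'})$ in total. Each of the $O(L^{A'})$ resulting initial intervals is a union of intervals $(y,2y]$ as above and an interval of length $O(YL^{-A'})$. The lemma follows.
\end{proof}

\begin{lemma}\label{lem:Eisenstein}
Let $r(m)$ be the number of ideals of norm $m$ in a quadratic field $K$. Fix integers $s\ne0$ and $h$. Let $M_0$ be a fixed positive multiple of $s$, of the discriminant of $K$, and of $h$ if $h\ne0$. For $(a,M_0)=1$,
\[
 \sum_{\substack{m\le y\\m\equiv a\ (M_0)}}r(m)\Delta_c(sm+h)=o(y).
\]
\end{lemma}
\begin{proof}
We may assume that $s>0$. Take $M=sM_0$ and $Y=2sy$. We have $r=1*\chi_K$, where $\chi_K$ is the character of $K$, and $\chi_K(p)=1$ for $p\equiv1\pmod M$. For $l$ as in Proposition~\ref{prop:TK}, the hyperbola method gives
\[
 \sum_{\substack{m\le y\\l\mid sm+h}}r(m)=L(1,\chi_K)\frac yl\prod_{p\mid l}\Bigl(\kappa-\frac1p\Bigr)+O(l^{O(1)}y^{1/2}),
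\]
where $\kappa=1$ if $h\ne0$ and $\kappa=2$ if $h=0$. So that proposition applies to $n=sm+h$, weighted by $r(m)$.

Suppose that $h\ne0$. We replace $\Delta_c$ by $\alpha_c*\beta$ and use the identity
\[
 r(m)=\sum_{q\mid m,\ q\le\sqrt y}\chi_K(q)+\chi_K(a)\sum_{q\mid m,\ q\sqrt y<m}\chi_K(q)\qquad(m\equiv a\bmod M_0).
\]
Here $q\le\sqrt y$ and $(q,M_0)=1$. For each $q$, the conditions on $m$ say that $n$ lies in an interval, that $n\equiv h\pmod q$, and that $n\equiv sa+h\pmod M$. Lemma~\ref{lem:level} gives the claim.

Suppose that $h=0$, so that we may take $s=1$. By Proposition~\ref{prop:TK}, the sum equals
\[
 \sum_{\substack{bm\le y\\m\equiv a\ (M_0)}}2^{-\Omega(b)}r(bm)\beta(b)\alpha_c(m)+o(y).
\]
We have $r(bm)=2^{\Omega(b)}r(m)$ unless $p^2\mid bm$ for some $p\ge Z_0$. There are $O(y/Z_0)$ exceptional values of $bm$, and by Cauchy--Schwarz they contribute $o(y)$. What remains is, by Lemma~\ref{lem:beta}, $\ll\sum_{m\le y}r(m)(y/m)L^{-A}=o(y)$.
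\end{proof}

\begin{proposition}\label{prop:norm}
Let $K$ be a quadratic field or $\Q\times\Q$, with maximal order $\mathcal O$ and norm $\Nm$. Fix $h\in\Z$, $\xi_0\in\mathcal O$, $M_1\ge1$, and a continuous compactly supported function $\omega$ on $K\otimes\R$. Then
\[
 \sum_{\substack{\xi\in\mathcal O\\\xi\equiv\xi_0\ (M_1)}}\omega(\xi/N)\Delta_c(\Nm\xi+h)=o(N^2).
\]
\end{proposition}
\begin{proof}
By splitting the residue class, we may assume that $M_1$ is divisible by the discriminant of $K$, and by $h$ if $h\ne0$.

\emph{The split case.} Here $\xi=(u,v)$ and $\Nm\xi=uv$. By approximation we may replace $\omega$ by the indicator of a rectangle. If $h=0$, fix $u\ne0$ and apply Proposition~\ref{prop:short} to the sum over $v$.

Let $h\ne0$. Write $u=u_1q$, where $q>0$ is coprime to $M_1$ and all prime factors of $u_1$ divide $M_1$. The integers $u$ with $|u_1|>J$ have upper density tending to zero as $J\to\infty$. So we may fix $u_1$, and also the class of $q$ modulo $M_1$. Take $M=|u_1|M_1$ and $Y=CN^2$ with $C$ large.

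The congruence $uv+h\equiv0\pmod p$ has $p-1$ solutions for $p\nmid h$. Hence Proposition~\ref{prop:TK}, applied on the whole rectangle, allows us to replace $\Delta_c(n)$ by $(\alpha_c*\beta)(|n|)$. For each $q\ll N$, the number $n=u_1qv+h$ runs through the integers of an interval that satisfy $n\equiv h\pmod q$ and lie in a fixed class modulo $M$. We conclude by applying Lemma~\ref{lem:level} to the positive and the negative $n$ separately.

\emph{The field case.} By approximation we may assume that $\Nm$ has a constant sign $\sigma\in\{\pm1\}$ on the support of $\omega$. Write $(\xi)=\fa\fb$, where $\fb$ is coprime to $M_1$ and all prime factors of $\fa$ divide $M_1$. As above, we may fix $\fa$. For a fractional ideal $\fb$ coprime to $M_1$ and for $z\in(K\otimes\R)^\times$, put
\[
 \Psi(\fb,z)=\sum_{\substack{\xi\in K^\times,\ (\xi)=\fa\fb\\\xi\equiv\xi_0\ (M_1)}}\omega(\xi/z).
\]
We must bound the sum of $\Psi(\fb,N)\Delta_c(s\Nm\fb+h)$ over integral $\fb$, where $s=\sigma\Nm\fa$.

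The function $\Psi$ is invariant under $(\fb,z)\mapsto(\zeta\fb,\zeta z)$ for $\zeta\in K^\times$ with $\zeta\equiv1\pmod{M_1}$. It is continuous and compactly supported on the quotient group. By the unit theorem and the finiteness of the class number, this group is the product of a compact group and the positive real scalars $z$. The characters of the compact factor are Hecke characters $\psi$ modulo $M_1$.

By the Stone--Weierstrass theorem, $\Psi(\fb,N)$ is uniformly approximated by finite linear combinations of functions $\psi(\fb)\mathbf 1_{\Nm\fb\le tN^2}$ with $t$ bounded. It therefore suffices to prove, for each fixed $\psi$, that
\begin{equation}\label{eq:Hecke}
 \sum_{m\le y}a_\psi(m)\Delta_c(sm+h)=o(y),\qquad\text{where }a_\psi(m)=\sum_{\Nm\fb=m}\psi(\fb).
\end{equation}

Suppose first that $\psi(\fb)=\psi(\bar\fb)$ for all $\fb$. By Hilbert's Theorem 90 for id\`ele classes, $\psi=\chi\circ\Nm$ for a Dirichlet character $\chi$ that is unramified outside $M_1$. Then $a_\psi(m)=\chi(m)r(m)\mathbf 1_{(m,M_1)=1}$. So \eqref{eq:Hecke} follows from Lemma~\ref{lem:Eisenstein}, with $M_0$ a power of $M_1$.

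Otherwise $\psi'(\fb)=\psi(\fb)/\psi(\bar\fb)$ is a nontrivial Hecke character. It is trivial on rational ideals, so it is not a power of the norm. For $p\nmid M_1$ we have $a_\psi(p)=0$ if $p$ is inert, and $|a_\psi(p)|^2=2+\psi'(\mathfrak p)+\psi'(\bar{\mathfrak p})$ if $(p)=\mathfrak p\bar{\mathfrak p}$. Hecke's prime ideal theorem gives $\sum_{p\le y}|a_\psi(p)|^2/p=\log\log y+O(1)$. By Cauchy--Schwarz over the split primes,
\[
 \sum_{p\le y}\frac{|a_\psi(p)|}p\le\frac1{\sqrt2}\log\log y+O(1).
\]
Shiu's bound \cite{Shiu} now gives $\sum_{m\le y}|a_\psi(m)|\ll y(\log y)^{1/\sqrt2-1}$. This proves \eqref{eq:Hecke}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quadratic}]
Write $P(\bn)=\bn^{\mathsf T}\mathsf A\bn+\ell(\bn)+P(\mathbf 0)$, with $\mathsf A$ symmetric and $\ell$ linear. If $\rank\mathsf A\ge3$, apply Theorem~\ref{thm:relative} with $R=1$. If $\rank\mathsf A=1$ and $\ell$ vanishes on $\ker\mathsf A$, then $P$ is a polynomial in one linear form, which is excluded. Two cases remain, and in each we verify the hypothesis of Lemma~\ref{lem:shift}.

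\emph{The case where $\ell$ does not vanish on $\ker\mathsf A$.} Choose $\bv\in\Z^k\cap\ker\mathsf A$ with $a=\ell(\bv)\ne0$. Put $Y=CN^2$ with $C$ large, and $H=\lfloor Y^{1/4}\rfloor$. Since $P(\bn+t\bv)=P(\bn)+at$ and $H=o(N)$,
\[
 \E\,\Delta_c(P(\bn))=\E\,\frac1H\sum_{t=1}^H\Delta_c(P(\bn)+at)+o(1).
\]
Choose $\bu\in\Z^k$ with $\bu^{\mathsf T}\mathsf A\bu\ne0$, and fix $\delta\in(0,1)$. Discard the points at which the directional derivative $\partial_{\bu}P$ has absolute value at most $\delta N$. They form a proportion $O(\delta)$ of the box.

Each value $y$ is taken at $O(N^{k-2}/\delta)$ of the remaining points. Indeed, $O(N^{k-2})$ cosets of $\Z\bu+\Z\bv$ meet the box. On each coset, the equation $P(\bn+s\bu)+at=y$ forces $P(\bn+s\bu)=y+O(N)$. This leaves $O(1/\delta)$ choices of $s$, and $s$ determines $t$. By Lemma~\ref{lem:almostall}, the expectation is $O(\delta)+o(1)$. Now let $\delta\to0$.

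\emph{The case where $\rank\mathsf A=2$ and $\ell$ vanishes on $\ker\mathsf A$.} In a suitable basis of $\Z^k$, the polynomial $P$ is a polynomial $P_0$ in the first two coordinates, with nondegenerate quadratic part. Up to a proportion $O(\delta)$, the box is a union of cubes from the grid of side $\delta N$ in the new coordinates. So it suffices to treat $P_0$ on the dilates by $N$ of a fixed square.

Complete the square and clear denominators. We obtain an algebra $K$ as in Proposition~\ref{prop:norm}, an injective affine map $\iota:\Z^2\to\mathcal O$, and integers $m_0\ne0$ and $h$ such that
\[
 m_0P_0=\Nm\circ\,\iota+h.
\]
The image of $\iota$ is a union of residue classes modulo some $M_1$. The factor $m_0$ only translates $c$. After approximating the indicator of the image of the square by continuous functions, we conclude by Proposition~\ref{prop:norm}.
\end{proof}

\end{document}
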